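\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\reals{\mathbb{R}}
\def\minimize{\mathop{\rm minimize}\limits}
\def\dom{\mathop{\rm dom}\nolimits}
\def\rge{\mathop{\rm rge}\nolimits}
\def\A{{\cal A}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\H{{\cal H}}
\def\N{{\cal N}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Incomplete market equilibria without event trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Radner equilibria exist in multiperiod incomplete markets on an arbitrary filtered probability space. The agents have heterogeneous time-additive concave utilities, and positions in one-period securities need not be bounded. Compactness is replaced by a linearity condition on the directions of recession of the economy, which holds automatically in the usual unconstrained models. The proof combines a recession argument from convex stochastic optimization with an adapted version of Fatou's lemma in several dimensions.
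\end{abstract}

\section{Introduction}

Fix a probability space $(\Omega,\F,P)$ and a filtration $(\F_t)_{t=0}^T$ of $P$-complete sigma-algebras, and consider a market where agents $i=1,\ldots,I$ trade $d_t\ge0$ instruments at date $t$. Portfolio processes $x$ and price processes $q$ are elements of
\[
\N=\{(x_t)_{t=0}^T\,|\,x_t\in L^0(\Omega,\F_t,P;\reals^{d_t})\}.
\]
Prices are quoted in units of a numeraire good. An agent who follows $x$ receives at date $t$ the net amount
\begin{equation}\label{budget}
c_t=x_{t-1}\cdot(R_t+B_tq_t)-q_t\cdot x_t
\end{equation}
of the numeraire, where $R_t$ is an $\F_t$-measurable vector of dividends and $B_t$ is a deterministic $d_{t-1}\times d_t$ matrix. The row of $B_t$ that corresponds to a long-lived security picks out its resale price. The row of a one-period security is zero, and a perishable good is an instrument with neither dividend nor resale value. We set $x_{-1}$, $R_0$, $B_0$, $R_{T+1}$ and $B_{T+1}$ equal to zero. Given $q$, agent $i$ solves
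\begin{equation}\label{p}\tag{P$^i$}
\minimize\quad E\sum_{t=0}^Tf^i_t(c_t,x_t,\omega)\quad\text{over $x\in\N$},
\end{equation}
where $f^i_t$ is an extended real-valued convex $\F_t$-normal integrand on $\reals\times\reals^{d_t}\times\Omega$; see \cite[Chapter~14]{rw98}. This function encodes the utility, the endowment and the constraints of the agent. An expectation whose integrand has a nonintegrable positive part is taken to be $+\infty$. An {\em equilibrium} consists of a $q\in\N$ and solutions $x^i$ of \eqref{p}, with finite optimal values, such that $\sum_ix^i=0$. The market for the numeraire then clears as well.

When $\Omega$ is finite, the existence of equilibria is classical. Radner~\cite{rad72} proved it under bounds on short sales. Hart~\cite{har75} showed that the bounds cannot simply be dropped when payoffs depend on future prices, while Geanakoplos and Polemarchakis~\cite{gp86} removed them for securities that pay in a numeraire. Much less is known for general $\Omega$. Hellwig~\cite{hel96}, Mas-Colell and Monteiro~\cite{mm96} and Mas-Colell and Zame~\cite{mz96} treated two dates, so that portfolios and security prices are finite-dimensional. They have nonnegative consumption and assume that obligations can be met out of endowments; \cite{mz96} shows that existence may fail otherwise. With more dates, Cheridito, Horst, Kupper and Pirvu~\cite{chkp16} obtained existence on general probability spaces for translation invariant preferences, where the distribution of wealth has no effect on prices. The infinite horizon results of Duffie, Geanakoplos, Mas-Colell and McLennan~\cite{dgmm94} and of Brumm, Kryczka and Kubler~\cite{bkk17} concern Markovian economies with bounded positions, and they use randomization or atomless shocks to convexify the set of continuations. To the best of our knowledge, existence for more than two dates, general expected utilities and a general filtration has remained open, even with a single good and unconstrained one-period securities.

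This paper settles that question for utilities that are bounded from above and integrable in a natural sense. The main result, Theorem~\ref{thm:main} in Section~\ref{sec:ex}, makes no assumption on the filtration and does not enlarge the probability space. It allows for several goods, redundant securities and random convex constraints, and for long-lived securities subject to arbitrarily small holding costs. Section~\ref{sec:app} deduces existence for nonnegative consumption under solvency constraints, which is a multiperiod counterpart of the two-date theorems. We do not treat an infinite horizon or hard bounds on long-lived securities.

The method comes from Pennanen and Perkki\"o~\cite{pp12}, who proved existence and the absence of a duality gap in convex stochastic programs. They let strategies range over all of $\N$ and assume that the directions of recession form a linear space. Once that space is factored out, the relevant strategies are almost surely bounded, and a measure theoretic argument takes the place of compactness. We apply this idea to the economy as a whole. In a static economy, the resulting linearity condition is of the type used by Hart~\cite{har74} and Werner~\cite{wer87}. The last step of \cite{pp12} is Koml\'os' theorem, which is of no use here because convex combinations of equilibria are not equilibria. Section~\ref{sec:cl} provides a substitute that involves no averaging.

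\section{Cluster points of adapted sequences}\label{sec:cl}

We show in this section that one can pass to the limit in a sequence of adapted processes, along random indices, in such a way that both adaptedness and conditional expectations are preserved. We write $E_t$ for the conditional expectation given $\F_t$, and call a sequence of random vectors {\em tight} if it is bounded in probability. For a tight sequence $(\xi^n)$ there is an increasing function $\varphi\ge0$ with $\varphi(r)\to\infty$ as $r\to\infty$ and $\sup_nE\varphi(|\xi^n|)<\infty$.

Two facts on random subsequences will be used; see Kabanov and Stricker~\cite{ks01}. Let $\xi^n$ and $\xi$ be $\G$-measurable. If $\xi$ is almost surely a cluster point of $(\xi^n)$, there are $\G$-measurable indices $n_1<n_2<\cdots$ with $\xi^{n_j}\to\xi$ almost surely. If $(\xi^n)$ is almost surely bounded, it has a $\G$-measurable cluster point.

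Our starting point is a classical result of Schmeidler~\cite{sch70} and Artstein~\cite{art79}, in the form given by Balder~\cite{bal84}.

\begin{lemma}[Fatou's lemma in several dimensions]\label{lem:fatou}
Let $g^j$ be integrable $\reals^k$-valued functions on a probability space. Assume that their componentwise negative parts are uniformly integrable and that $\int g^j$ converges. Then there is an integrable $g$ which is almost everywhere a cluster point of $(g^j)$ and satisfies $\int g\le\lim\int g^j$ componentwise.
\end{lemma}

The next lemma is a conditional version. Its measurability part is in the spirit of the parametrized selection theorems of Artstein~\cite{art89} and Mertens~\cite{mer03}; the latter was applied to stochastic games by Mertens and Parthasarathy~\cite{mp03}. We call $\psi:\reals_+\to\reals_+$ {\em superlinear} if $\psi(r)\ge r$ and $\psi(r)/r\to\infty$ as $r\to\infty$.

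\begin{lemma}\label{lem:cond}
Let $\G\subseteq\H\subseteq\F$ be complete sigma-algebras, and let $(Z^j,\Phi^j)$ be $\H$-measurable random vectors in $\reals^k\times\reals_+$ with $\psi(|Z^j|)\le\Phi^j$ for a superlinear $\psi$. Assume that $E[\Phi^j|\G]$ is finite and that, almost surely,
\[
E[Z^j|\G]\to b,\qquad E[\Phi^j|\G]\to\beta<\infty.
\]
Then there is an $\H$-measurable $(Z,\Phi)$ which is almost surely a cluster point of $(Z^j,\Phi^j)$ and satisfies $E[Z|\G]=b$ and $E[\Phi|\G]\le\beta$.
\end{lemma}

\begin{proof}
The sequence $W=(Z^j,\Phi^j)_{j\ge1}$ takes values in the Polish space $S=(\reals^{k+1})^{\mathbb N}$, so it has a regular conditional distribution $\kappa(\omega)$ given $\G$. Write the points of $S\times\reals^{k+1}$ as $(w,u)$, with $u=(u',u'')\in\reals^k\times\reals$. Let $\Pi(\omega)$ be the set of probability measures $\pi$ on $S\times\reals^{k+1}$ such that
\begin{enumerate}
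\item the first marginal of $\pi$ is $\kappa(\omega)$, and $u$ is $\pi$-almost surely a cluster point of $w$;
\item $\int|u|\,d\pi<\infty$, $\int u'\,d\pi=b(\omega)$ and $\int u''\,d\pi\le\beta(\omega)$;
\item $\pi$ is carried by the graph of a Borel function of $w$.
\end{enumerate}
For almost every $\omega$, the coordinates $Z^j$ are uniformly integrable under $\kappa(\omega)$. Lemma~\ref{lem:fatou}, applied on $(S,\kappa(\omega))$ to $(Z^j,-Z^j,\Phi^j)$, then shows that $\Pi(\omega)$ is nonempty.

To see that the third condition is Borel, take a refining sequence of finite partitions that generates the Borel sets of $S$. Let $G_l(\pi,w)$ be the $\pi$-mean of $u$ given the cell of the $l$th partition that contains $w$, and let $G=\lim_lG_l$. Undefined means and limits are set to zero. The function $G$ is jointly Borel. If $\int|u|\,d\pi<\infty$, then by martingale convergence $G(\pi,\cdot)$ is the conditional mean of $u$ given $w$. The third condition is thus equivalent to $\pi\{(w,u)\,|\,u=G(\pi,w)\}=1$.

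It follows that the graph of $\Pi$ is product measurable. Since $\G$ is complete, $\Pi$ has a $\G$-measurable selector $\pi(\omega)$; see \cite[Theorem~III.22]{cv77}. Set $(Z,\Phi)(\omega)=G(\pi(\omega),W(\omega))$. This is $\H$-measurable, and the conditional distribution of $(W,(Z,\Phi))$ given $\G$ is $\pi(\omega)$. The claims now follow from the first two conditions.
\end{proof}

\begin{theorem}\label{thm:cl}
Let $\xi^n=(\xi^n_t)_{t=0}^T$ and $Z^n=(Z^n_t)_{t=1}^T$ be adapted processes with values in Euclidean spaces. Assume for each $t$ that $(\xi^n_t)_n$ is tight and $(Z^n_t)_n$ is uniformly integrable, and let $b^n_t=E_tZ^n_{t+1}$. Then there are adapted processes $\xi$ and $Z$, with $Z$ integrable, and random indices $n_1<n_2<\cdots$ such that, almost surely and for all $t$,
\[
\xi_t^{n_j}\to\xi_t,\qquad Z_t^{n_j}\to Z_t,\qquad b_{t-1}^{n_j}\to E_{t-1}Z_t.
\]
\end{theorem}

\begin{proof}
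Set $Z^n_0=0$ and $b^n_T=0$. By tightness and the theorem of de la Vall\'ee-Poussin, there are an increasing unbounded $\varphi\ge0$ and a superlinear $\psi$ such that
\[
\Phi^n=\sum_t\big[\varphi(|\xi^n_t|)+\psi(|Z^n_t|)\big]
\]
is bounded in $L^1$. The variable $\Phi^n_t=E_t\Phi^n$ dominates $\varphi(|\xi^n_t|)$, $\psi(|Z^n_t|)$ and $|b^n_t|$. Hence $X^n_t=(\xi^n_t,Z^n_t,b^n_t,\Phi^n_t)$ is bounded along any subsequence along which $\Phi^n_t$ is.

We construct, for $t=0,\ldots,T$, an $\F_t$-measurable subsequence of the previous one along which $X^n_t$ converges to some $(\xi_t,Z_t,b_t,\Phi_t)$. By Fatou's lemma, $\Phi_0=\liminf\Phi^n_0$ is integrable. Take an $\F_0$-measurable subsequence along which $\Phi^n_0\to\Phi_0$, and refine it so that $X^n_0$ converges.

Suppose that the indices $n_j$ have been chosen for a date $t<T$. Since they are $\F_t$-measurable,
\[
E_t[Z^{n_j}_{t+1}]=b^{n_j}_t\to b_t,\qquad E_t[\Phi^{n_j}_{t+1}]=\Phi^{n_j}_t\to\Phi_t.
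\]
Lemma~\ref{lem:cond} gives an $\F_{t+1}$-measurable cluster point $(Z_{t+1},\Phi_{t+1})$ of $(Z^{n_j}_{t+1},\Phi^{n_j}_{t+1})$ with $E_tZ_{t+1}=b_t$ and $E_t\Phi_{t+1}\le\Phi_t$. Take an $\F_{t+1}$-measurable subsequence that converges to it, and refine it so that $X^n_{t+1}$ converges. The limits of the earlier dates are unaffected. The indices obtained at date $T$ have the required properties, and $E|Z_t|\le E\Phi_t\le E\Phi_0<\infty$.
\end{proof}

Tightness will be verified one $\omega$ at a time, by means of the following observation.

\begin{lemma}\label{lem:tight}
Let $(\zeta^n)$ be tight. Assume that, for almost every $\omega$, the sequence $\xi^n(\omega)$ is bounded along every subsequence along which $\zeta^n(\omega)$ is bounded. Then $(\xi^n)$ is tight.
\end{lemma}

\begin{proof}
Otherwise there are $\epsilon>0$ and $n_1<n_2<\cdots$ with $P(|\xi^{n_j}|>j)\ge2\epsilon$. Choose $r$ so that $P(|\zeta^n|>r)\le\epsilon$ for all $n$. With probability at least $\epsilon$, the inequalities $|\xi^{n_j}|>j$ and $|\zeta^{n_j}|\le r$ hold together for infinitely many $j$, which contradicts the assumption.
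\end{proof}

\section{Existence of equilibria}\label{sec:ex}

We turn to the market of the introduction. The argument $\omega$ will usually be omitted, and so will the index $i$ in statements about every agent. Let $\rho_t=1+|R_t|$ and
\[
D^i_t=\{x\in\reals^{d_t}\,|\,f^i_t(c,x)<\infty\text{ for some }c\}.
\]
Let $\kappa_t(\omega)$ be the conditional distribution of $R_{t+1}$ given $\F_t$, and let $L_t(\omega)$ be the smallest linear subspace that carries it. The portfolios orthogonal to $L_t$ are those that pay no dividend. Since $L_t$ is the range of the matrix $\int rr^\top(1+|r|^2)^{-1}\kappa_t(dr)$, the projection onto $L_t$ is $\F_t$-measurable.

The recession function of a closed proper convex function $f$ is denoted by $f^\infty$. We have $f^\infty(\zeta)\le0$ if and only if $\zeta$ is a direction of recession of the nonempty level sets of $f$, and $f^\infty(\pm\zeta)\le0$ if and only if $f$ is constant in the direction $\zeta$; see \cite[Section~8]{roc70}. Define
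\[
N_t=\Big\{(\gamma^i,\eta^i)_{i=1}^I\,\Big|\,(f^i_t)^\infty(\gamma^i,\eta^i)\le0,\ \eta^i\perp L_t,\ \sum_i\gamma^i\le0,\ \sum_i\eta^i=0\Big\}.
\]
This cone consists of the reallocations that can be scaled up indefinitely without harming anyone. The following are assumed for all $i$ and $t$, almost surely.
\begin{enumerate}
\item[(A1)] There is an integrable $\alpha$ with $f^i_t\ge-\alpha$. The variables $f^i_t(-k\rho_t,0)$ and $f^i_t(0,B_t^\top u)$ are integrable for all constants $k\ge0$ and $u\in\reals^{d_{t-1}}$.
\item[(A2)] $f^i_t(c',x)<f^i_t(c,x)$ whenever $c'>c$ and $f^i_t(c,x)<\infty$.
\item[(A3)] The origin is an interior point of $\sum_iD^i_t$.
\item[(A4)] $N_t$ is a linear space.
\item[(A5)] $(f^i_t)^\infty(\gamma,\eta)\le0$ implies $B_{t+1}^\top\eta=0$.
\end{enumerate}
Condition (A4) is the counterpart of the linearity condition of \cite{pp12}. Condition (A5) says that large positions in long-lived securities are costly; a restriction of this kind is to be expected in view of \cite{har75}. Both (A5) and the last requirement of (A1) add nothing when $B=0$.

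We begin with sufficient optimality conditions. Throughout, $z_t=(c_t,x_t)$ with $c$ given by \eqref{budget}. Subgradients of $f_t$ are written as $y_t=(-m_t,v_t)$, so that $m_t$ is the marginal utility of the numeraire, and we set
\begin{equation}\label{Z}
Z_t=m_t(R_t+B_tq_t),\qquad Z_{T+1}=0.
\end{equation}
Rearranging the sum gives, for any $x\in\N$ and any $y$,
\begin{equation}\label{parts}
\sum_{t=0}^Ty_t\cdot z_t=\sum_{t=0}^Tx_t\cdot(m_tq_t+v_t-Z_{t+1}).
\end{equation}

\begin{lemma}\label{lem:opt}
Let $q,x\in\N$ be such that $\sum_tf_t(z_t)$ has an integrable negative part. Assume that there is an adapted $y$ for which $Z$ is integrable and
\begin{equation}\label{euler}
y_t\in\partial f_t(z_t),\qquad m_tq_t+v_t=E_tZ_{t+1},\qquad t=0,\ldots,T.
\end{equation}
Then $x$ solves the agent's problem.
\end{lemma}

\begin{proof}
Let $x'\in\N$ be such that $E\sum_tf_t(z'_t)<\infty$. The subgradient inequality and \eqref{parts}, applied to $x'-x$, give
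\[
\sum_tf_t(z'_t)-\sum_tf_t(z_t)\ge\sum_{t<T}(x'_t-x_t)\cdot(E_tZ_{t+1}-Z_{t+1})=:M_T.
\]
Thus $M_T$ is the terminal value of a martingale transform, and its positive part is integrable. Such a transform is a true martingale; see Jacod and Shiryaev~\cite[Theorems~1 and~2]{js98}. Hence $EM_T=0$, which proves the claim.
\end{proof}

Next we solve \eqref{euler} approximately, by restricting the agents to a finite subfiltration. The approximation has to respect conditional expectations with respect to the original filtration. We therefore choose the partitions backwards in time, so that each one resolves the conditional distribution of the next. The need to approximate conditional distributions is familiar from the discretization of multistage stochastic programs; see Pflug and Pichler~\cite{pp12b}.

\begin{lemma}\label{lem:app}
Assume (A1) and (A2). For each $n\ge1$ there are a constant $\lambda\ge n$ and adapted processes $q$, $x^i$ and $y^i$ such that, with
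\[
p_t=z_t-y_t/n,\qquad s_t=\sum_ix^i_t,\qquad \delta_t=m_tq_t+v_t+x_t/n-E_tZ_{t+1},
\]
the following hold for every agent and every $t$.
\begin{enumerate}
\item[(a)] $|x_t|\le n$, $m_t\ge0$, $y_t\in\partial f_t(p_t)$ and $q_t=\lambda(s_t-B_t^\top s_{t-1})$.
\item[(b)] $y_t\cdot z_t$, $f_t(p_t)$, $|y_t|^2/n$ and $n\delta_t$ are bounded in $L^1$, uniformly in $n$.
\item[(c)] $m_t$ and $Z_t$ are uniformly integrable as $n$ varies.
\item[(d)] $s_t$ and $(\sum_ic^i_t)^+$ are tight as $n$ varies.
\end{enumerate}
\end{lemma}

\begin{proof}
{\em Regularization.} Fix $n$ and let
\[
F_t(z)=\min_p\{f_t(p)+\tfrac n2|z-p|^2\}
\]
be the Moreau envelope. It is convex, continuously differentiable and nonincreasing in $c$, and $y=\nabla F_t(z)$ satisfies $y\in\partial f_t(z-y/n)$; see \cite[Theorem~2.26]{rw98}. We have
\[
-\alpha\le F_t(c,x)\le f_t(c,0)+\tfrac n2|x|^2.
\]
By (A1), the supremum of $|F_t|$ over $\{|c|\le k\rho_t,\ |x|\le k\}$ is therefore integrable for every $k$. Applying the gradient inequality to the increments $(-\rho_t,0)$ and $(0,e)$, $|e|\le1$, we see that the supremum of $m\rho_t+|v|$ over the same set is integrable too.

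The closed convex set $\{(c,x)\,|\,c\le0,\ |x|\le n+1,\ f^i_t(c,x)\le n\}$ is bounded, because (A2) excludes $(-1,0)$ as a direction of recession. Let $h^i_t$ be the maximum of $|c|$ over this set, or zero if the set is empty. Choose $\lambda\ge n$ so that
\begin{equation}\label{lambda}
P\Big(In|R_t|+\sum_i(h^i_t+1)>\lambda\Big)\le1/n,\qquad t=0,\ldots,T.
\end{equation}
Given portfolio processes $x^i$ with $|x^i_t|\le n$, define $q$ by the formula in (a), let $y_t=\nabla F_t(z_t)$, and put
\[
g_t=m_tq_t+v_t+x_t/n-Z_{t+1}.
\]
Then (a) holds and $\delta_t=E_tg_t$.

{\em The partitions.} Let $\A_{T+1}=\{\Omega\}$, and suppose that a finite partition $\A_{t+1}$ has been chosen. If all portfolios up to date $t$ are constant and those of date $t+1$ are constant on the cells of $\A_{t+1}$, then $(g^i_t)_i=\Gamma(\theta,\omega)$, where $\theta$ is the list of these constants. Here $\theta$ ranges over a compact set $\Theta$ and $\Gamma$ is continuous in $\theta$. By the bounds above, $\Gamma$ is a Bochner integrable random element of the separable space of continuous vector functions on $\Theta$. There are thus a finite partition $\A_t\subseteq\F_t$ and a random element $\bar\Gamma$, constant on its cells, with $E\|E_t\Gamma-\bar\Gamma\|_\infty\le1/n$.

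Having chosen $\A_T,\ldots,\A_0$ in this way, let $\G_t=\sigma(\A_0,\ldots,\A_t)$. If the portfolios are adapted to $(\G_t)$, then $(g^i_t)_i=\Gamma(\theta)$ for a $\G_t$-measurable $\theta$. Its conditional expectation given $\F_t$ is $(E_t\Gamma)(\theta)$, which is within $1/n$ in $L^1$ of the $\G_t$-measurable variable $\bar\Gamma(\theta)$. It follows that
\begin{equation}\label{disc}
E\big|\delta_t-E[g_t|\G_t]\big|\le2/n.
\end{equation}

{\em The fixed point.} The $(\G_t)$-adapted portfolio processes with $|x_t|\le n$ form a finite-dimensional compact convex set. On this set,
\[
E\sum_t\big[F_t(c_t,x_t)+\tfrac1{2n}|x_t|^2\big]
\]
is strictly convex in $x$, and it is jointly continuous in $x$ and the $(\G_t)$-adapted price process $q$. Its minimizer is therefore unique and continuous in $q$. Composing with the formula for $q$ in (a) and applying Brouwer's theorem, we obtain portfolios $x^i$ that are optimal at the prices they generate. The first order conditions say that $E[g_t|\G_t]$ is a nonpositive multiple of $x_t$ that vanishes where $|x_t|<n$. Hence $x_t\cdot E[g_t|\G_t]=-n|E[g_t|\G_t]|$, and \eqref{parts} gives
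\begin{equation}\label{energy}
E\sum_t\Big[y_t\cdot z_t+|x_t|^2/n+n\big|E[g_t|\G_t]\big|\Big]=0.
\end{equation}

{\em The estimates.} Since $y_t\in\partial f_t(p_t)$ and $y_t\cdot z_t=y_t\cdot p_t+|y_t|^2/n$, we have
\begin{equation}\label{sub}
y_t\cdot\bar z+f_t(p_t)+|y_t|^2/n\le y_t\cdot z_t+f_t(\bar z)\quad\text{for all }\bar z.
\end{equation}
With $\bar z=0$, this gives $y_t\cdot z_t\ge-\alpha-f_t(0)$. Each term of \eqref{energy} is thus bounded in $L^1$ by a constant that depends only on $\alpha$ and the $f_t(0)$. Together with \eqref{sub} and \eqref{disc}, this proves (b).

Let $\bar z$ be $(-\rho_t,0)$ or $(0,B_t^\top u)$. Applying \eqref{sub} to $k\bar z$, we get
\[
(y_t\cdot\bar z)^+\le\frac{|y_t\cdot z_t|}k+\frac{|f_t(k\bar z)+\alpha|}k.
\]
The first term is of order $1/k$ in $L^1$ uniformly in $n$, and the second is integrable and independent of $n$. Hence $m_t\rho_t$ and $B_tv_t$ are uniformly integrable. We also have
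\[
Z_t=m_tR_t+B_t(E_tZ_{t+1}-v_t-x_t/n+\delta_t),
\]
where $|x_t/n|\le1$ and $\delta_t\to0$ in $L^1$. Backward induction now gives (c).

Finally, summing \eqref{budget} over the agents yields
\begin{equation}\label{agg}
\sum_ic^i_t=s_{t-1}\cdot R_t-|q_t|^2/\lambda.
\end{equation}
By (b), outside an event of probability $O(1/n)$ we have $f^i_t(p^i_t)\le n$ and $|p^i_t-z^i_t|\le1$, and so $c^i_t\ge-h^i_t-1$, for all $i$. By \eqref{lambda} and \eqref{agg}, it follows that $|q_t/\lambda|\le1$ outside an event of probability $O(1/n)$. Thus $s_t=B_t^\top s_{t-1}+q_t/\lambda$ is tight by induction on $t$, and \eqref{agg} gives the rest of (d).
\end{proof}

The linearity condition enters in the next lemma. As in \cite{pp12}, a recession argument bounds the component orthogonal to $N_t$. The component in $N_t$ cannot simply be discarded, since the approximate prices may assign it a nonzero value. It is controlled instead by the term $x_t/n$ in $\delta_t$.

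\begin{lemma}\label{lem:bdd}
Under (A1)--(A5), the variables $z^i_t$, $y^i_t$ and $q_t$ of Lemma~\ref{lem:app} are tight as $n$ varies.
\end{lemma}

\begin{proof}
Let $w^i_t=x^i_{t-1}\cdot(R_t+B_tq_t)$, and set $w^i_{T+1}=0$ and $q_{T+1}=0$. We assume that $w^i_{t+1}$ and $q_{t+1}$ are tight and prove the claim for date $t$. This completes a backward induction, since $w^i_t=c^i_t+q_t\cdot x^i_t$. We drop the index $t$ and write $B=B_{t+1}$ and $b^i=E_tZ^i_{t+1}$.

The variable $|x^i\cdot R_{t+1}|/(1+|B^\top x^i|)$ is at most $|w^i_{t+1}|+|q_{t+1}|$, so it is tight. For a suitable increasing unbounded $\varphi\ge0$, the sequences
\[
J^i=\int\varphi\left(\frac{|x^i\cdot r|}{1+|B^\top x^i|}\right)\kappa(dr)
\]
are then bounded in $L^1$. Since $R_{t+1}\in L$ almost surely, \eqref{Z} shows that $b^i\in L+\rge B$ almost surely. By Lemmas~\ref{lem:tight} and~\ref{lem:app}, it suffices to fix $\omega$ outside a null set and a subsequence along which
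\[
y^i\cdot z^i,\quad f^i(p^i),\quad p^i-z^i,\quad n\delta^i,\quad m^i,\quad b^i,\quad J^i,\quad s,\quad\Big(\sum_ic^i\Big)^+
\]
are bounded, and to show that $z=(z^i)_i$, $q$ and $v^i$ are bounded along it. We pass to further subsequences without mention. By (A4) and (A5), every $\zeta=(\gamma^i,\eta^i)_i\in N$ has the following properties: $f^i$ is constant in the direction $\zeta^i$, $\eta^i\perp L+\rge B$, and $\sum_i\zeta^i=0$.

{\em The component orthogonal to $N$.} Let $\hat z$ be the projection of $z$ onto $N^\perp$, and let $\hat p=p-z+\hat z$. Replacing $(z,p)$ by $(\hat z,\hat p)$ does not change $f^i(p^i)$, $\partial f^i(p^i)$, $J^i$ or $\sum_iz^i$. Suppose that $|\hat z|\to\infty$ and $\hat z/|\hat z|\to\zeta=(\gamma^i,\eta^i)_i$. Since $f^i(\hat p^i)$ and $\hat p-\hat z$ are bounded, we get $(f^i)^\infty(\zeta^i)\le0$, and so $B^\top\eta^i=0$ by (A5). The integrand of $J^i$ therefore tends to infinity at every $r$ with $\eta^i\cdot r\ne0$, and Fatou's lemma gives $\eta^i\perp L$. The bounds on $s$ and $\sum_ic^i$ give $\sum_i\eta^i=0$ and $\sum_i\gamma^i\le0$. Thus $\zeta$ is a unit vector in $N\cap N^\perp$, which is impossible. Hence $\hat z$ and $\hat p$ are bounded.

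{\em The prices.} Along any subsequence where $v^i$ is bounded, $m^i$ stays away from zero. Otherwise, since $\partial f^i$ has a closed graph, $f^i$ would have a subgradient of the form $(0,v)$ at a cluster point of $\hat p^i$, contrary to (A2). By the definition of $\delta^i$, the sum $m^iq+v^i$ is bounded.

Suppose that $|q|\to\infty$ and $q/|q|\to\bar q$. Then $m^i|q|\to\infty$ for each $i$, because otherwise $v^i$ would be bounded and $m^i\to0$ along a subsequence. For a fixed $(\bar c,\bar x)\in\dom f^i$, inequality \eqref{sub} bounds $v^i\cdot\bar x$ from above, and so $m^iq\cdot\bar x$ from below. Dividing by $m^i|q|$, we get $\bar q\cdot\bar x\ge0$. Thus the unit vector $\bar q$ is nonnegative on $\sum_iD^i$, contrary to (A3). Hence $q$ and $v^i$ are bounded, and $m^i$ stays in a compact subset of $(0,\infty)$.

{\em The component in $N$.} Suppose that $|z|\to\infty$ and $z/|z|\to\zeta=(\gamma^i,\eta^i)_i$. Since $\hat z$ is bounded, $\zeta\in N$. Therefore $y^i\cdot\zeta^i=0$ and $b^i\cdot\eta^i=0$, so that
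\[
\delta^i\cdot\eta^i=m^i(q\cdot\eta^i+\gamma^i)+x^i\cdot\eta^i/n.
\]
Multiplying by $n/m^i$ and summing over $i$ eliminates the price:
\[
\sum_i\frac{x^i\cdot\eta^i}{m^i}=\sum_i\frac{n\delta^i\cdot\eta^i}{m^i}.
\]
The right side is bounded. Dividing by $|z|$ and using $x^i/|z|\to\eta^i$, we get $\eta^i=0$ for all $i$. Then $f^i$ is constant in the direction $(\gamma^i,0)$, so $\gamma^i=0$ by (A2). This contradicts $|\zeta|=1$.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{thm:main}
Under (A1)--(A5), there exists an equilibrium. Moreover, it can be chosen so that each agent has an adapted $y=(-m,v)$ with $m>0$ for which $Z$ is integrable and \eqref{euler} holds.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:app} and~\ref{lem:bdd}, Theorem~\ref{thm:cl} applies to the processes
\[
\big(q_t,(z^i_t,y^i_t,n\delta^i_t)_i\big)\quad\text{and}\quad(Z^i_t)_i
\]
of Lemma~\ref{lem:app}. Denote the adapted limits again by $q$, $z^i$, $y^i$ and $Z^i$. Since the convergence takes place along the same indices for all dates, \eqref{budget} and \eqref{Z} hold in the limit. Along these indices, $y^i_t/n$, $x^i_t/n$, $\delta^i_t$ and $q_t/\lambda$ tend to zero almost surely.

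The graph of $\partial f^i_t$ is closed, so $y^i_t\in\partial f^i_t(z^i_t)$, and then $m^i_t>0$ by (A2). The conditional expectations in the definition of $\delta^i_t$ converge to $E_tZ^i_{t+1}$, which gives the equation in \eqref{euler}. The formula for $q$ in Lemma~\ref{lem:app}(a) gives $s_t=B_t^\top s_{t-1}$ in the limit, so $\sum_ix^i_t=0$ for every $t$. By Lemma~\ref{lem:opt}, each $x^i$ is optimal. The optimal values are finite, since $f^i_t\ge-\alpha$ and $f^i_t(0,0)$ is integrable.
\end{proof}

The linearity condition cannot be omitted, even in a deterministic economy.

\begin{example}
Let $T=1$, $I=2$, $d_0=2$, $d_1=0$ and $R_1=(1,0)$. Both agents have the disutility $\exp(-e^i_t-c)$, with $e^1_0=2$, $e^2_0=-2$ and $e^1_1=e^2_1=0$. Write portfolios as $(a,b)$. The first agent is constrained by $a\le1-\exp(-b)$ and the second is unconstrained. All assumptions except (A4) hold.

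The problem of the second agent has a solution only if $q_0=(\pi,0)$ with $\pi>0$. At such prices the first agent can reach exactly the positions $a<1$. Optimal positions are then interior, so they satisfy $(1+\pi)a^i=e^i_0-\ln\pi$. Market clearing gives $\pi=1$ and $a^1=1$, which is not feasible. There is thus no equilibrium.
\end{example}

\section{An application to exchange economies}\label{sec:app}

We first spell out Theorem~\ref{thm:main} for the standard model with one good. Here the linearity condition imposes no restriction on the securities.

\begin{example}[One good]\label{ex:one}
Let $d_T=0$ and $B=0$, and let
\[
f^i_t(c,x)=-u^i_t(e^i_t+c),
\]
where $u^i_t:\reals\to\reals$ is concave, strictly increasing and bounded from above, and $e^i$ is an adapted endowment. Assume that $u^i_t(e^i_t-k\rho_t)$ is integrable for all $k\ge0$, as is the case when endowments and dividends are bounded. Conditions (A1)--(A3) and (A5) are then clear. We have $(f^i_t)^\infty(\gamma,\eta)\le0$ if and only if $\gamma\ge0$, so
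\[
N_t=\Big\{(0,\eta^i)_i\,\Big|\,\eta^i\perp L_t,\ \sum_i\eta^i=0\Big\}
\]
is linear. An equilibrium therefore exists for every filtration and every family of one-period securities with these integrability properties.

For a general $B$, add the holding cost $\epsilon|B_{t+1}^\top x|$ to $f^i_t$, where $\epsilon>0$ is arbitrary. Then (A5) holds, and $N_t$ is the subspace of the above space where $B_{t+1}^\top\eta^i=0$ for all $i$. Thus an equilibrium exists with long-lived securities as well.
\end{example}

Condition (A1) requires that the consumption of the numeraire be allowed to take arbitrary negative values. The example of \cite{mz96} indicates that something must take its place when consumption is nonnegative. It is enough that the admissible portfolios leave each agent solvent by a margin.

\begin{theorem}\label{thm:solv}
Assume that $B=0$, that $R$ is integrable and that (A2)--(A4) hold. Assume also that there are constants $K,\epsilon>0$ and adapted processes $a^i$ with values in $[0,K]$ such that
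\[
f^i_t\ge-K,\qquad f^i_t(-a^i_t-\epsilon,0)\le K,
\]
and such that $x\cdot R_{t+1}\ge-a^i_{t+1}$ almost surely for every $\F_t$-measurable selector $x$ of $D^i_t$, $t<T$. Then the conclusions of Theorem~\ref{thm:main} hold, and the marginal utilities $m^i$ are bounded.
\end{theorem}

\begin{proof}
For $\Lambda>0$, let
\[
\tilde f_t(c,x)=\min_{r\ge0}\{f_t(c+r,x)+\Lambda r\}.
\]
Since $f_t$ is bounded from below, the minimum is attained. By \cite[Theorem~9.2]{roc70} and \cite[Proposition~14.47]{rw98}, $\tilde f_t$ is a convex normal integrand with
\[
\tilde f_t^\infty(\gamma,\eta)=\min_{r\ge0}\{f_t^\infty(\gamma+r,\eta)+\Lambda r\}.
\]
As $f_t^\infty\ge0$, the functions $\tilde f_t^\infty$ and $f_t^\infty$ vanish on the same set. The sets $N_t$ and $D_t$ are therefore unchanged, and (A2) is inherited. Also, $-K\le\tilde f_t$ and $\tilde f_t(-k\rho_t,0)\le K+\Lambda k\rho_t$, so (A1) holds. Theorem~\ref{thm:main} thus gives an equilibrium of the modified economy that satisfies \eqref{euler}.

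In this equilibrium, the amounts $w^i_t=x^i_{t-1}\cdot R_t$ satisfy $w^i_t\ge-a^i_t$ and $\sum_iw^i_t=0$, so $w^i_t\le IK$. Apply the subgradient inequality at $z_t$ to the point $\bar z=(w_t-\epsilon,0)$, where $\tilde f_t(\bar z)\le K$. Since $w_t-c_t=q_t\cdot x_t$, we get
\[
2K\ge y_t\cdot(\bar z-z_t)=\epsilon m_t-(m_tq_t+v_t)\cdot x_t=\epsilon m_t-E_t[m_{t+1}w_{t+1}],
\]
where the last term is zero for $t=T$. By backward induction, $m_t$ is bounded by a constant that does not depend on $\Lambda$. Let $\Lambda$ exceed that constant. If $r$ attains the minimum that defines $\tilde f_t(z_t)$, then
\[
\tilde f_t(z_t)-m_tr\le\tilde f_t(c_t+r,x_t)\le f_t(c_t+r,x_t)=\tilde f_t(z_t)-\Lambda r,
\]
so $r=0$. Thus $f_t(z_t)=\tilde f_t(z_t)$. Since $f_t\ge\tilde f_t$, it follows that $y_t\in\partial f_t(z_t)$ and that the portfolios are optimal in the original economy.
\end{proof}

\begin{example}[Several goods and nonnegative consumption]\label{ex:goods}
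Let there be $\ell\ge0$ perishable goods besides the numeraire, and write $x=(\theta,\xi)$, where $\xi\in\reals^\ell$ is the net purchase of these goods and $\theta$ is a portfolio of one-period securities with bounded dividends $\bar R$. No securities are traded at date $T$. Let $u^i_t$ be an upper semicontinuous concave function on $\reals^{1+\ell}$ that is finite on the open positive orthant, equal to $-\infty$ outside the closed orthant, and strictly increasing in its first argument where it is finite. Assume that all components of the adapted endowments $e^i_t$ lie in an interval $[3\epsilon,\bar e]$ with $\epsilon>0$. Let $a^i_t+2\epsilon$ be the endowment of the numeraire, and set
\[
f^i_t(c,x)=
\begin{cases}
-u^i_t(e^i_t+(c,\xi)) & \text{if $t=T$ or $P(\theta\cdot\bar R_{t+1}\ge-a^i_{t+1}\,|\,\F_t)=1$},\\
+\infty & \text{otherwise}.
\end{cases}
\]
The origin is interior to each $D^i_t$, and $f^i_t(-a^i_t-\epsilon,0)$ is bounded. In a direction of recession, no consumption decreases. In an element of $N_t$, the consumptions are therefore unchanged, and $N_t$ is the linear space of market clearing portfolios that pay no dividend. If the utilities are bounded from above, Theorem~\ref{thm:solv} gives an equilibrium.

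The upper bound is not needed. Let $h$ be a concave strictly increasing function that is bounded from above and equals the identity below a level exceeding all the values of the $u^i_t$ on $[0,I\bar e]^{1+\ell}$. Take an equilibrium for the utilities $h\circ u^i_t$, with $h(-\infty)=-\infty$. Its consumptions lie in $[0,I\bar e]^{1+\ell}$, and near this set $h\circ u^i_t=u^i_t$. Conditions \eqref{euler} thus hold for the original utilities, and Lemma~\ref{lem:opt} applies. In particular, logarithmic and power utilities with heterogeneous risk aversions are covered.
\end{example}

\begin{remark}
No regularity of the data in $\omega$ beyond measurability has been used, and the conditional distributions of the shocks may have both atoms and diffuse parts. Since Theorem~\ref{thm:cl} selects cluster points rather than averages, the equilibrium is adapted to the given filtration. It may depend on the whole history even when the data are Markovian.
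\end{remark}

\end{document}
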